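\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\fH}{\mathfrak H}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title[Derivatives of modular functions at CM points]{On the transcendence type of the derivatives of Siegel modular functions at CM points}
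\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of the results}

At an imaginary quadratic point $\tau$, the derivative $j'(\tau)$ is an algebraic multiple of $\omega^2/\pi$, where $\omega$ is a period of an elliptic curve with complex multiplication. Chudnovsky's method shows that $\omega^2/\pi$ is transcendental, and even that it has finite transcendence type (\cite{C}, \cite{Ph}, \cite{Br}). We prove the corresponding quantitative statement for all the derivatives of the Siegel modular functions of any degree, at any CM point. We then deduce a theorem of Andr\'e--Oort type for the zeros of these derivatives.

We use the following notations.

\begin{itemize}
\item[] $\fH_g$ $=$ the Siegel half space, open in the group $Z_g$ of symmetric matrices of order $g$;
\item[] $S=\Gamma\backslash\fH_g$, with its usual model over $\Qb$, for a principal congruence subgroup $\Gamma$ of level $\ge3$; a \emph{modular function} is an element of $\Qb(S)$;
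\item[] $M$ $=$ the field generated by the modular functions and their partial derivatives of all orders with respect to the $\tau_{jl}$ (we do not divide the derivations by $2\pi i$);
\item[] $M_\tau$ $=$ the field generated over $\Qb$ by the values at $\tau\in\fH_g$ of all the derivatives of the modular functions which are holomorphic at $\tau$;
\item[] $\MT(\tau)$ $=$ the Mumford--Tate group of the abelian variety attached to $\tau$;
\item[] $K\subset\CC$ $=$ a CM field, Galois over $\QQ$, of degree $2n\ge4$. We say that $K$ \emph{splits} a CM point if it splits a CM algebra by which the abelian variety has complex multiplication. Every CM point is split by some $K$.
\end{itemize}

The height of a polynomial with integer coefficients is the largest absolute value of its coefficients.

\begin{theorem}
Let $\tau\in\fH_g$ be a CM point split by $K$. The field $M_\tau$ has transcendence degree $\dim\MT(\tau)-1$, and it has finite transcendence type. More precisely, let $\theta_1,\dots,\theta_s\in\CC$ be algebraic over $M_\tau$ and let $\varepsilon>0$. There is $c>0$ such that, for all $D,H\ge1$ and all $P\in\ZZ[X_1,\dots,X_s]$ of degree $\le D$ and height $\le H$, either $P(\theta)=0$ or
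\begin{equation}\label{main}
\log|P(\theta)|\ge-c\,D^{2n+\varepsilon}\,(\log H+D^{6n}).
\end{equation}
\end{theorem}

The general case reduces to a single $n$-tuple of numbers for each $K$. Let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_n$ be a CM type of $K$. Let $A'$ and $A''$ be abelian varieties over $\Qb$ with complex multiplication by $K$, of types $(\sigma_1,\sigma_2,\dots,\sigma_n)$ and $(\bar\sigma_1,\sigma_2,\dots,\sigma_n)$. Denote by $\omega_i'$, $\omega_i''$ non-zero periods of algebraic de Rham classes of $A'$, $A''$ on which $K$ acts through $\sigma_i$, and put
$$u_i=\omega_i'/\omega_i''\qquad(1\le i\le n).$$

\begin{theorem}
For $\theta=(u_1,\dots,u_n)$, inequality \eqref{main} holds for every non-zero polynomial $P\in\ZZ[X_1,\dots,X_n]$. In particular, the $u_i$ are algebraically independent.
\end{theorem}

\begin{corollary}
Let $m$ be an integer with $\varphi(m)=2n\ge4$. The conclusion of Theorem~1 concerning $P(\theta)$ holds for the numbers $\theta_a=\Gamma(a/m)/\sqrt\pi$, $0<a<m$.
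\end{corollary}

For example, every non-zero $P\in\ZZ[X_1,X_2]$ satisfies
$$\log\bigl|P\bigl(\Gamma(\tfrac15)/\sqrt\pi,\ \Gamma(\tfrac25)/\sqrt\pi\bigr)\bigr|\ge-c\,D^{4+\varepsilon}(\log H+D^{12}).$$
Moreover, no quotient $\Gamma(a_1)\cdots\Gamma(a_r)/\Gamma(b_1)\cdots\Gamma(b_r)$ with non-integral rational arguments is a Liouville number, or a $U$-number in Mahler's classification.

Our second result concerns a fixed function and a varying CM point.

\begin{theorem}
Let $f$ be a non-zero element of $M$. The CM points of $\fH_g$ which lie on the divisor of $f$ project to a subset of $S$ which is not Zariski dense.
\end{theorem}

The divisor of $f$ is in general not invariant under $\Gamma$, and its image in $S$ need not be algebraic.

\medskip
Bertrand and Zudilin \cite{BZ} computed the transcendence degree of the differential field of Siegel modular functions, and pointed to the periods of abelian varieties as the arithmetic problem behind it. Fonseca \cite{Fo} developed this programme with Nesterenko's theorem \cite{N} as a model. The qualitative question for CM periods, with $\pi$ included, is answered in the recent preprint \cite{O}. We know that work through the statements reproduced in \cite{X}, Input~3.1, which give no lower bound for $|P(\theta)|$. Thus the algebraic independence in Theorems~1 and~2 is not new, although we prove it independently of \cite{O}; the new assertion is \eqref{main}. The measures that we know in the literature concern elliptic curves (\cite{Ph}, \cite{Br}, \cite{N}), or correspond to transcendence degree two \cite{G}. For the $j$-function, the analogue of Theorem~3 was conjectured by Pila, and proved by Spence \cite{Sp} under a hypothesis of algebraic independence.

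Our results have three limitations. The box principle shows that the exponent $2n$ in Theorem~2 cannot be lowered below $n$, and we do not know its true value. The number $\pi$ itself is not covered. Finally, nothing is claimed at points without complex multiplication.

\medskip
Here is the idea of the proof of Theorem~2. The product $A'\times A''$ is a point of a Shimura curve (\S\,2; the same pairs of CM types occur in \cite{YZ}). For a large prime $p$ and $C=p^n$, we consider about $C^2$ isogenous points in a small disc. Up to factors $p^\varepsilon$, the following orders of magnitude hold:
$$
\begin{array}{ll}
\text{gain from the Schwarz lemma}&C^2,\\
\text{number of Galois conjugates of each point}&C,\\
\text{number of monomials of degree }O(p)\text{ in }u&C,\\
\text{the same, modulo }P&CD/p.
\end{array}
$$
The first line exactly balances the product of the next two. A polynomial $P$ which is very small at $u$ allows us to replace the third line by the fourth, and this gives a contradiction. The argument is carried out in \S\,4 with an interpolation determinant in the sense of Laurent \cite{L}. It rests on the interpolation lemma of \S\,3 and on estimates postponed to \S\,5. The use of isogenous points in a transcendence proof goes back to \cite{BDGP}. Theorem~3 is proved in \S\,6.

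\section{Periods, derivatives and a Shimura curve}

Let $G=\mathrm{PGSp}_{2g}$. Let $\cP\to S$ be the $G$-torsor whose fibre at $s$ consists of the symplectic similitudes from $\CC^{2g}$ to the de Rham homology at $s$, modulo scalars. It carries the Gauss--Manin connection. The period matrix is a horizontal map $\Pi\colon\fH_g\to\cP$, with $\Pi(\gamma\tau)\gamma=\Pi(\tau)$ for $\gamma\in\Gamma$. Pulling back the Hodge filtration defines a morphism $\Lambda$ from $\cP$ to the Lagrangian Grassmannian $\check\fH_g\supset Z_g\supset\fH_g$, such that
$$\Lambda(e\alpha)=\alpha^{-1}\Lambda(e)\quad(\alpha\in G),\qquad\Lambda(\Pi(\tau))=\tau .$$
The torsor, the connection and $\Lambda$ are defined over $\Qb$, and $\Lambda$ is a local isomorphism on each leaf. Hence the $\partial/\partial\tau_{jl}$ lift to horizontal vector fields over $\Qb$ on $\cP^\circ=\Lambda^{-1}(Z_g)$, which commute with the group of translations $Z_g\subset G$. So every element of $M$ is the composition of $\Pi$ with a $Z_g$-invariant rational function on $\cP^\circ$, and
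$$M_\tau\subset\Qb(\Pi(\tau)).$$

At a CM point, $\Qb(\Pi(\tau))$ is generated by the quotients of the periods of the eigenclasses. We recall the monomial relations between these periods. Let $\mathfrak X$ be the group of functions $\chi\colon\Gal(K/\QQ)\to\ZZ$ for which $\chi(s)+\chi(\bar s)$ is constant.

\begin{lemma}[Shimura \cite{S}, \S\,32; see also \cite{D}]
There is a homomorphism $\mathrm{per}\colon\mathfrak X\to\CC^\times/\Qb^\times$ with the following property. Let $A/\Qb$ have complex multiplication by an algebra split by $K$, and let $\sigma$ be a homomorphism from this algebra to $K$. Put $\chi_\sigma(s)=1$ if $s\sigma$ belongs to the type of $A$, and $\chi_\sigma(s)=0$ otherwise. Then the non-zero periods of the algebraic $\sigma$-eigenclasses represent $\mathrm{per}(\chi_\sigma)$.
\end{lemma}

The $\chi_\sigma$ generate the character group of the Mumford--Tate group of $A$. The function which corresponds to $u_i$ is $1$ at $\sigma_i^{-1}$, is $-1$ at $\bar\sigma_i^{-1}$, and vanishes elsewhere. These $n$ functions form a basis of $\{\chi:\chi(s)+\chi(\bar s)=0\}$. Therefore every quotient of two periods as in Lemma~1 is an algebraic multiple of a Laurent monomial in $u$.

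\medskip
We now fix $K$. Let $\cO$ be its ring of integers and $K_0$ its real subfield, and write $a_i=\sigma_i(a)$. Choose an integer $\delta\in K_0$ with $\delta_1>0$ and $\delta_i<0$ for $i>1$. The hermitian form $|v'|^2-\delta|v''|^2$ on $K^2$ has signature $(1,1)$ at $\sigma_1$ and is positive definite at the other places.

For $z\in\CC$ with $\delta_1|z|^2<1$, define a complex structure on $K^2\otimes\RR=\bigoplus_i\CC^2$ as follows. On the summands $i>1$, and on the line $\CC(1,z)$ of the first summand, it is multiplication by $\sqrt{-1}$. On the orthogonal of that line it is multiplication by $-\sqrt{-1}$. The quotient by $\cO^2$ is an abelian variety $A_z$ with an action of $\cO$ and a structure of level $12$. It is polarized by the trace of the hermitian form multiplied by a suitable totally imaginary integer. We may take $A_0=A'\times A''$.

The $A_z$ fill a connected component $X$ of a fine moduli scheme. This is a smooth curve, projective because $n\ge2$. We write $x(z)\in X$ for the class of $A_z$, and $A_x$ for the fibre of the universal family at $x$. The curve, the family, the point $x(0)$ and the decomposition of $A_0$ are defined over a number field $k$ with $K\subset k\subset\CC$.

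Let $\cH$ be the relative de Rham homology, and $\cH_i$ the flat subbundle of rank $2$ on which $K$ acts through $\sigma_i$. By Borel's density theorem, the monodromy of $\bigoplus\cH_i$ is Zariski dense in $\mathrm{SL}_2^n$. The comparison isomorphisms
$$\Omega_i(z)\colon\CC^2\to\cH_{i,x(z)}$$
are horizontal, and $\Omega_i(0)=e_i\diag(\omega_i',\omega_i'')$ for $k$-rational frames $e_i$ (after enlarging $k$). From now on we drop the index $i$ in $n$-tuples of frames or matrices, and we put
$$t(U)=\bigl(\diag(U_i,1)\bigr)_{1\le i\le n}.$$

Choose over $k$ an affine open set $X^\circ\ni x(0)$ with affine coordinates $y$, frames on $X^\circ$ for the eigenbundles of $\cH$, and a regular function $\xi$ which vanishes at $x(0)$ and whose differential has no zero on $X^\circ$. Multiplying $\xi$ by an integer, we may assume that $z\mapsto\xi(x(z))$ is an isomorphism from a neighbourhood $\mathcal U$ of $0$, with $x(\mathcal U)\subset X^\circ$, onto the disc $|\xi|<2$.

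For $a,b\in\cO$, put
$$\gamma=\begin{pmatrix}b&\delta\bar a\\a&\bar b\end{pmatrix},\qquad
\gamma^*=\begin{pmatrix}\bar b&-\delta\bar a\\-a&b\end{pmatrix},\qquad
\nu=\det\gamma=b\bar b-\delta a\bar a .$$
Then $\gamma\gamma^*=\nu$, and $\gamma$ multiplies the hermitian form by $\nu$. If $\nu$ is totally positive, $\gamma$ induces an isogeny $f_\gamma\colon A_0\to A_{z_\gamma}$, where $z_\gamma=a_1/b_1$. We write $x_\gamma=x(z_\gamma)$. From $\Omega(z_\gamma)\gamma=f_{\gamma*}\Omega(0)$ we get
\begin{equation}\label{hecke}
(f_{\gamma*}e)\,t(u)\,\gamma^*=\Bigl(\frac{\nu_i}{\omega_i''}\,\Omega_i(z_\gamma)\Bigr)_{1\le i\le n}.
\end{equation}

In \S\S\,2--5, $p$ is a large prime which splits completely in $K$, and $C=p^n$. Implied constants depend only on the data fixed above. The notation $A\preceq B$ means that $A\ll_\varepsilon p^\varepsilon B$ for every $\varepsilon>0$. The next statement is proved in \S\,5.

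\begin{proposition}
There is a set $\Sigma$ of matrices $\gamma$, divided according to the determinant $\nu$ into $O(C)$ subsets $\Sigma_\nu$. There are also disjoint finite sets $X_\nu\subset X^\circ(\Qb)$, stable under $\Gal(\Qb/k)$, and $\cO$-linear isogenies $f_x\colon A_0\to A_x$ for $x\in X_\nu$, compatible with the Galois action. These data have the following properties.
\begin{itemize}
\item[(i)] $C^2\preceq|\Sigma|\ll C^2$ and $|X_\nu|\preceq C$.
\item[(ii)] For $\gamma\in\Sigma_\nu$ we have $z_\gamma\in\mathcal U$, $|\xi(x_\gamma)|\le\frac14$, $x_\gamma\in X_\nu$ and $f_{x_\gamma}=f_\gamma$.
\item[(iii)] For each $\nu$, the points $((a_i:b_i))_i\in(\mathbb P^1)^n$, $\gamma\in\Sigma_\nu$, impose independent conditions on the forms of multidegree $(p,\dots,p)$.
\item[(iv)] The matrices $\gamma$, the coordinates $y(x)$ and the matrices of the frames $e_x=f_{x*}e$ have absolute logarithmic affine height $O(\log p)$.
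\end{itemize}
\end{proposition}

\section{Interpolation along the Gauss--Manin connection}

Put $d=3p-2$. Let $E$ be the space of complex polynomials $F(h,U)$ in $n$ matrices $h_i$ of order $2$ and $n$ variables $U_i$, which are homogeneous of degree $d$ in each $h_i$ and of degree $<2p$ in each $U_i$. Thus $\dim E\ll C^4$. Letting $h_i$ range over $\mathrm{Hom}(\CC^2,\cH_i)$, we obtain in the same way a flat bundle $\cE$ on $X$.

Call a subspace of $E$ \emph{invariant} if it is stable under left multiplication of $h$ by $\mathrm{SL}_2^n$; by homogeneity, it is then stable under $\mathrm{GL}_2^n$. The density of the monodromy shows that the flat subbundles of $\cE$ correspond to the invariant subspaces of $E$. This correspondence can be read in any frames of the $\cH_i$, at any point.

Let $Q$ be the space of polynomials of degree $<5p$ in each $U_i$, and let $T\ge C^6$ be an integer. For $x\in X_\nu$, let $Y_x(s)$ denote parallel transport from $x$ to the nearby point where $\xi=\xi(x)+s$. For $\gamma\in\Sigma_\nu$ and a section $F$ of $\cE$ near $x$, we define
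$$J_{x,\gamma}(F)=F\bigl(Y_x(s)\,e_x\,t(U)\,\gamma^*,\,U\bigr)\bmod s^T\ \in\ Q[s]/(s^T).$$
Here $x$ and $\gamma$ vary independently in $X_\nu$ and $\Sigma_\nu$. This makes the family of the $J_{x,\gamma}$ rational over $k$.

A \emph{monomial of order $L$} is a section of $\cE$ over $X^\circ$ which is the product of a monomial of degree $\le L$ in $y$, a monomial in the entries of $h$ with respect to the chosen frames, and a monomial in $U$.

\begin{proposition}
There are an integer $L$ with $T\le L\preceq T$, a monomial $U^{m_0}\in Q$, and subsets $\Sigma'_\nu\subset\Sigma_\nu$ whose union $\Sigma'$ has at least $|\Sigma|/2$ elements, with the following property. Every family of elements of $U^{m_0}\,\CC[s]/(s^T)$, indexed by the pairs $(x,\gamma)\in\bigcup_\nu X_\nu\times\Sigma'_\nu$, is of the form $(J_{x,\gamma}(F))$ for a linear combination $F$ of monomials of order $L$.
\end{proposition}

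The proof combines a maximal destabilizing subspace, as in \cite{FW}, with a form of Shidlovsky's lemma (cf.~\cite{BB}). We first work in one fibre. Define
$$\rho_\nu\colon E\to Q^{\Sigma_\nu},\qquad\rho_\nu(F)=\bigl(F(t(U)\gamma^*,U)\bigr)_{\gamma\in\Sigma_\nu}.$$
Let $I$ be the set of exponents $m$ with $p\le m_i<2p$ for all $i$. Let $\mathcal B$ be the set of $n$-tuples of matrices $\bigl(\begin{smallmatrix}q_i&r_i\\0&1\end{smallmatrix}\bigr)$ with $q_i,r_i\in\{1,\dots,p\}$. Thus $|I|=C$ and $|\mathcal B|=C^2$.

\begin{lemma}
Given $\beta_0\in\mathcal B$, $\gamma_0\in\Sigma_\nu$ and $m\in I$, there is $F\in E$ such that $F(\beta\,t(U)\gamma^*,U)$ is equal to $U^m$ for $(\beta,\gamma)=(\beta_0,\gamma_0)$, and to $0$ for the other pairs in $\mathcal B\times\Sigma_\nu$.
\end{lemma}

\begin{proof}
The bottom rows of $\beta\,t(U)\gamma^*$ are the $(-a_i,b_i)$. By Proposition~1\,(iii), there is a form $F_0$ of multidegree $(p,\dots,p)$ in the bottom rows of $h$ which vanishes at these points for $\gamma\ne\gamma_0$, but not for $\gamma=\gamma_0$. Let $q_i,r_i$ be the entries of $\beta_0$, write $h^{(i)}$ for the $i$-th component of $h\gamma_0$, and consider
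$$F_0\prod_{i=1}^n\Bigl(U_i^{m_i-p+1}\prod_{q\ne q_i}\bigl(h^{(i)}_{11}-qU_ih^{(i)}_{22}\bigr)\prod_{r\ne r_i}\bigl(h^{(i)}_{12}-rh^{(i)}_{22}\bigr)\Bigr),$$
where $q,r$ run over $\{1,\dots,p\}$. This polynomial lies in $E$. At $h=\beta\,t(U)\gamma_0^*$ we have $h\gamma_0=\nu\beta\,t(U)$. Its value there is therefore $0$ if $\beta\ne\beta_0$, and a non-zero multiple of $U^m$ if $\beta=\beta_0$.
\end{proof}

Put $C_1=\max(C,\max_\nu|X_\nu|)$ and $\mu=c_1C_1/C$, where $c_1\ge1$ is a large constant. Then $1\le\mu\preceq1$.

\begin{lemma}
There are an invariant subspace $E'\subset E$, an exponent $m_0\in I$ and subspaces $W_\nu\subset\CC^{\Sigma_\nu}$ such that
$$U^{m_0}W_\nu\subset\rho_\nu(E'),\qquad\sum_\nu\dim W_\nu\ge|\Sigma|/2,$$
and such that every invariant subspace $E''\subset E'$ satisfies
\begin{equation}\label{slope}
\sum_\nu|X_\nu|\,\dim\bigl(\rho_\nu(E')/\rho_\nu(E'')\bigr)\le\mu\dim(E'/E'').
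\end{equation}
\end{lemma}

\begin{proof}
On invariant subspaces, consider the function
$$\Phi(E_1)=\mu\dim E_1-\sum_\nu|X_\nu|\dim\rho_\nu(E_1).$$
It satisfies $\Phi(E_1+E_2)+\Phi(E_1\cap E_2)\ge\Phi(E_1)+\Phi(E_2)$. So there is a largest subspace $E'$ at which $\Phi$ attains its maximum, and \eqref{slope} holds for it. The inequality $\Phi(E')\ge\Phi(E)$ gives
\begin{equation}\label{codim}
\mu\codim E'\le5^nCC_1|\Sigma| .
\end{equation}

For $w\in(\CC^\times)^n$, put $F^w(h,U)=F(t(w)h,wU)$. This operation permutes the invariant subspaces, and $\rho_\nu(F^w)(U)=\rho_\nu(F)(wU)$. Hence it preserves $\Phi$, and therefore $E'$. It follows that $\rho_\nu(E')$ is graded:
$$\rho_\nu(E')=\bigoplus_mU^mW_{\nu,m},\qquad W_{\nu,m}\subset\CC^{\Sigma_\nu}.$$

Now compose $\rho_\nu$ with the left multiplications by the $C^2$ elements of $\mathcal B$. Since $E'$ is invariant, we get a linear map
$$E/E'\longrightarrow\bigl(Q^{\Sigma_\nu}/\rho_\nu(E')\bigr)^{\mathcal B}.$$
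By Lemma~2, its image contains all the graded pieces of degree $m\in I$. Thus
$$C^2\sum_{m\in I}\codim W_{\nu,m}\le\codim E' .$$
We sum over the $O(C)$ values of $\nu$, average over the $C$ elements of $I$, and use \eqref{codim}. This gives $m_0\in I$ with
$$\sum_\nu\codim W_{\nu,m_0}\ll\frac{C_1|\Sigma|}{\mu C}=\frac{|\Sigma|}{c_1}.$$
If $c_1$ is large enough, the spaces $W_\nu=W_{\nu,m_0}$ are as required.
\end{proof}

\begin{proof}[Proof of Proposition~2]
Choose $\Sigma'_\nu\subset\Sigma_\nu$ so that $W_\nu$ projects isomorphically onto $\CC^{\Sigma'_\nu}$. Let $\cE'$ be the flat subbundle attached to $E'$. Near $x\in X_\nu$, trivialize it by the horizontal frames $Y_x(s)e_x$. The maps $J_{x,\gamma}$ then define a surjection of sheaves
$$\cE'\longrightarrow\mathcal T=\bigoplus_\nu\bigoplus_{x\in X_\nu}\rho_\nu(E')[s]/(s^T).$$
Let $\cK$ be its kernel. In this trivialization $\cK$ is generated by $E'\cap\ker\rho_\nu$ and $s^TE'$. So the connection induces on $\cK$ a connection with logarithmic poles along $\bigcup X_\nu$. The sheaf of logarithmic differentials has degree
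$$\kappa=2\,\mathrm{genus}(X)-2+\sum_\nu|X_\nu|\preceq C^2 .$$

Let $0=\cK_0\subset\dots\subset\cK_l=\cK$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_l$. Let $j<l$ be the largest index with $\mu_j-\mu_{j+1}>\kappa$, or $j=0$ if there is none. The connection induces a linear map from $\cK_j$ to $\cK/\cK_j$ twisted by the logarithmic differentials, and this map vanishes because of the slopes. Hence $\cK_j=\cK\cap\cE''$ for a flat subbundle $\cE''\subset\cE'$, attached to some invariant $E''\subset E'$.

The flat bundle $\cE'/\cE''$ has degree $0$. It contains $\cK/\cK_j$, with colength equal to $T$ times the left-hand side of \eqref{slope}. So $\cK/\cK_j$ has slope $\ge-\mu T$, and by the choice of $j$,
$$\mu_l\ge-\mu T-\kappa\dim E .$$
Take a point $\infty\in X\setminus X^\circ$ and put $L_0=\lceil\mu T\rceil+\kappa(\dim E+1)$. By Serre duality, $H^1(X,\cK(L_0\infty))=0$. Hence the global sections of $\cE'(L_0\infty)$ map onto those of $\mathcal T$. Since $U^{m_0}W_\nu\subset\rho_\nu(E')$, they realize all the prescribed families.

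In the chosen frames, the coefficients of these sections are regular on $X^\circ$, with poles of order $O(L_0+p)$ outside. So the sections are combinations of monomials of order $L$, for some $L$ with $L_0\le L\ll L_0+p$. Finally, $\kappa\dim E\preceq C^6\le T$, so that $T\le L\preceq T$.
\end{proof}

\section{Proof of Theorems 1 and 2}

Let $P\in\ZZ[U_1,\dots,U_n]$ be non-zero, of degree $\le D$ and height $\le H$. We may assume that $|P(u)|=e^{-V}$ with $0\le V\le\infty$. Let $p\ge D$ and $T\ge C^6$ be parameters, and take $L$, $m_0$, $\Sigma'$ from Proposition~2. Put
$$N=|\Sigma'|\,T,\qquad\text{so that}\quad C^2T\preceq N\ll C^2T .$$
Let $k'\subset\CC$ be a finite Galois extension of $k$ over which the points of all the $X_\nu$ are defined. Its places $v$ are given the weights $n_v=[k'_v:\QQ_v]/[k':\QQ]$, and $|\cdot|_v$ extends one of the usual absolute values of $\QQ$.

\step{1}{Construction of a matrix.}
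A \emph{block} is a triple $(x,\gamma,j)$ with $(x,\gamma)\in\bigcup_\nu X_\nu\times\Sigma'_\nu$ and $0\le j<T$. There are at most $C_1N$ blocks. Each block has $(5p)^n$ rows $(x,\gamma,j,m)$, one for each monomial $U^m\in Q$. The rows with $m=m_0$ are called \emph{marked}.

We use two kinds of columns. A monomial $F$ of order $L$ gives an \emph{$F$-column}, whose entry in row $(x,\gamma,j,m)$ is the coefficient of $s^jU^m$ in $J_{x,\gamma}(F)$. A block and an exponent $m$ with $0\le m_i<5p-D$ give a \emph{$P$-column}, which contains the coefficients of $U^mP$ in that block and zeros elsewhere.

The $P$-columns are linearly independent. Complete them by $F$-columns to a basis of the span of all the columns. We obtain a matrix over $k'$ with, say, $R$ independent columns, and $R\le5^nCC_1N$. Let $\Delta\ne0$ be the vector of its minors of order $R$, and let $\|\Delta\|_v$ denote the maximum norm.

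We need two properties of this matrix. First, by Proposition~2, its column space contains the unit vector of every marked row. Second, $\Gal(k'/k)$ acts on it by permuting the blocks and the $P$-columns. So $\|\Delta\|_v$ depends only on the place of $k$ below $v$.

\step{2}{An upper bound at every place.}
Let $M_{x,v}\ge1$ be the bound given by Lemma~4 of \S\,5 for the entries of the $F$-columns in the rows with first index $x$. It satisfies $\sum_vn_v\log M_{x,v}\ll L\log p$.

Expand a minor as a sum over permutations. In a non-zero term, the $P$-columns of each block occupy $(5p-D)^n$ rows of that block. This leaves at most
$$N_0=(5p)^n-(5p-D)^n\ll CD/p$$
rows of the block for the $F$-columns. Hence $\log\|\Delta\|_v\le B_v$, where
$$B_v=N_0\sum_{(x,\gamma,j)}\log M_{x,v}+\begin{cases}R\log(RH)&\text{if }v\mid\infty,\\0&\text{otherwise.}\end{cases}$$
The number $B_v$ also depends only on the place of $k$ below $v$. Since $L\preceq T$ and $\log R\ll\log T\ll T/p$, we have
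\begin{equation}\label{cost}
\sum_vn_vB_v\preceq NC^2\Bigl(\frac{DT}p+\log H\Bigr).
\end{equation}

\step{3}{At the place $v$ defined by $k'\subset\CC$, there are constants $c_2,c_3>0$ with}
\begin{equation}\label{gain}
\log\|\Delta\|_v\le B_v+c_2NL-c_3N\min(N,V).
\end{equation}

Consider a non-zero minor. Its rows form a basis of the linear forms on the column space. That space contains the unit vectors of the marked rows. Evaluating on these vectors, we see that all the marked rows belong to the minor, and that every unmarked row of the matrix is a combination of the \emph{unmarked} rows of the minor.

So the minor is unchanged if, for each of the $N$ pairs $(\gamma,j)$ with $\gamma\in\Sigma'$ and $j<T$, we replace the row $(x_\gamma,\gamma,j,m_0)$ by
$$\sum_mu^{m-m_0}\cdot\text{row }(x_\gamma,\gamma,j,m).$$
We compute this new row. In the $P$-columns of its own block, its entries are the numbers $u^{m-m_0}P(u)$. In the other $P$-columns they are zero.

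To describe the $F$-columns, view $\psi_F=F(\Omega(z),u)$ as a function of $\xi$ on $\mathcal U$. It is holomorphic and bounded by $e^{O(L)}$ for $|\xi|\le1$. By \eqref{hecke}, Proposition~1\,(ii) and the horizontality of $\Omega$, the new entry is
$$u^{-m_0}\prod_i\Bigl(\frac{\nu_i}{\omega_i''}\Bigr)^d\cdot\frac{\psi_F^{(j)}(\xi(x_\gamma))}{j!}.$$
For $l\ge0$, let $\mathbf r_l$ be the row which has the $l$-th Taylor coefficient of $\psi_F$ at $0$ in each $F$-column, and zeros in the $P$-columns. Its entries are bounded by $e^{O(L)}$. Since $\binom lj4^{-(l-j)}\le4^j2^{-l}$, each new row has the form
$$P(u)\,\mathbf r+\sum_{l\ge0}a_l\,\mathbf r_l,\qquad|a_l|\le e^{O(L)}2^{-l},$$
where $\mathbf r$ is supported on the $P$-columns of the block and has entries bounded by $e^{O(L)}$. The rows $\mathbf r_l$ do not depend on $(\gamma,j)$.

Expand the minor by linearity in the $N$ new rows. The argument of Step~2 bounds each determinant in the expansion by $\exp(B_v+O(NL))$, and those in which some $\mathbf r_l$ is repeated vanish. Fix the set of new rows for which some $\mathbf r_l$ is chosen, and let $N'$ be its cardinality. Distinct indices $l_1,\dots,l_{N'}$ have sum at least $N'(N'-1)/2$. Hence the corresponding coefficients have total absolute value at most
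$$e^{O(NL)}\,|P(u)|^{N-N'}\,2^{-N'(N'-1)/4}\Bigl(\sum_{l\ge0}2^{-l/2}\Bigr)^{N'}.$$
There are $2^N$ such sets, and one of $N'$, $N-N'$ is at least $N/2$. This proves \eqref{gain}.

\step{4}{Proof of Theorem 2.}
Inequality \eqref{gain} holds at all the places of $k'$ above the given place of $k$, and their total weight is at least $1/[k:\QQ]$. The product formula gives $\sum_vn_v\log\|\Delta\|_v\ge0$. Together with \eqref{cost}, this yields
\begin{equation}\label{final}
\min(N,V)\preceq C^2\Bigl(\frac{DT}p+\log H\Bigr).
\end{equation}
Fix $0<\varepsilon<1$ and a constant $c_4$ which is large in terms of $\varepsilon$. By Chebotarev's theorem we can choose $p$, completely split in $K$, between $c_4D^{1+\varepsilon}$ and $2c_4D^{1+\varepsilon}$. Put $T=C^6+\lceil p^\varepsilon\log H\rceil$. Then $D/p\le p^{-\varepsilon/2}$, so \eqref{final} gives
$$\min(N,V)\preceq C^2T\,p^{-\varepsilon/2}.$$
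Since $C^2T\preceq N$ and $p$ is large, the minimum is not $N$. Therefore
$$V<N\ll C^2T\ll_\varepsilon D^{2n+O(\varepsilon)}(\log H+D^{6n}),$$
and Theorem~2 is proved.

\step{5}{Proof of Theorem 1 and of the Corollary.}
Suppose that $\theta_1,\dots,\theta_s$ are algebraic over $\QQ(u)$, and that $P(\theta)\ne0$. Represent the multiplications by the $\theta_i$ on $\QQ(u,\theta)$ by matrices over $\QQ(u)$, and let $q\in\ZZ[u]$ be a common denominator of their entries. The norm of $q^DP(\theta)$ is the value at $u$ of a non-zero integral polynomial, of degree $O(D)$ and logarithmic height $O(D+\log H)$. The absolute value of this norm is at most $|P(\theta)|\,e^{O(D+\log H)}$. So Theorem~2 implies \eqref{main} for $\theta$.

Let $\tau$ be a CM point split by $K$. By Lemma~1, $M_\tau\subset\Qb(\Pi(\tau))\subset\Qb(u)$, which gives the measure in Theorem~1. Let $T_\tau$ be the image of $\MT(\tau)$ in $G$. Its character group is generated by the differences of the $\chi_\sigma$. By Lemma~1 and Theorem~2, $\Qb(\Pi(\tau))$ therefore has transcendence degree $\dim T_\tau=\dim\MT(\tau)-1$. The variety $\Pi(\tau)T_\tau$ is defined over $\Qb$ \cite{D}, so
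\begin{equation}\label{closure}
\text{the $\Qb$-Zariski closure of $\Pi(\tau)$ is $\Pi(\tau)T_\tau$.}
\end{equation}
At the point $\Pi(\tau)\alpha$, $\alpha\in T_\tau$, the lifted derivatives of a modular function $\lambda$ take as values the derivatives of $\lambda\circ\alpha$ at $\tau$. These values determine $\alpha$, because modular functions give local coordinates at $\tau$. So the lifted derivatives separate the points of $\Pi(\tau)T_\tau$, and they generate its function field. Thus $M_\tau=\Qb(\Pi(\tau))$, and Theorem~1 is proved.

For the Corollary, take $K=\QQ(e^{2\pi i/m})$ and write $\sim$ for equality up to $\Qb^\times$. If $a,b,a+b\in\frac1m\ZZ\setminus\ZZ$, then $B(a,b)$ is a period of an eigenclass on the Jacobian of the Fermat curve of degree $m$ (\cite{D}, \S\,7). By Lemma~1, the number $B(a,b)^2/\pi\sim B(a,b)/B(1-a,1-b)$ lies in $\Qb(u)$. If $a$ has exact denominator $m'\ge2$, then
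$$\bigl(\Gamma(a)/\sqrt\pi\bigr)^{m'}\sim\prod_{j=1}^{m'-2}\bigl(B(a,ja)/\sqrt\pi\bigr).$$
So the numbers $\theta_a$ are algebraic over $\QQ(u)$, and the Corollary follows. For $m=5$, the Jacobian of $y^2=x^5-1$ has a Mumford--Tate group of dimension $3$. Hence $\theta_1,\theta_2$ are algebraically independent, which gives the example of \S\,1.\qed

\begin{remark}
The factor $C^2$ in front of $\log H$ in \eqref{final} accounts for the exponent $2n$. One factor $C$ counts the monomials in $u$, as in the box principle. The other arises because the height of $P$ enters at all the points of $X_\nu$, whereas the smallness of $P(u)$ is used only at $x_\gamma$.
\end{remark}

\section{Auxiliary estimates on isogenous points}

We now prove the two statements used in \S\S\,2--4.

\begin{proof}[Proof of Proposition~1]
Fix a small $\eta>0$. Let $\Sigma^0$ be the set of matrices $\gamma$ for which
$$|a_i|^2\le\eta p,\qquad p\le|b_i|^2\le(1+\eta)p\qquad(1\le i\le n),$$
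$$a\equiv0\pmod{12},\qquad b\equiv1\pmod{12\delta},\qquad a\text{ is prime to }b\bar b .$$
If $\eta$ is small enough, then $0.9p\le\nu_i\le1.2p$ for all $i$, $z_\gamma\in\mathcal U$ and $|\xi(x_\gamma)|\le\frac14$. In particular $\nu$ takes $O(C)$ values. The number of choices for $b$ is of the order of $C$. For each of them, inclusion--exclusion shows that the number of choices for $a$ is
$$c_5\,C\prod_{\mathfrak q\mid b\bar b}(1-N\mathfrak q^{-1})+O_\varepsilon(p^{n-1/2+\varepsilon}),\qquad c_5>0 .$$
Hence $C^2\preceq|\Sigma^0|\ll C^2$.

\smallskip
\emph{The sets $X_\nu$.} For $\gamma\in\Sigma^0$, the element $\nu$ is prime to $12\delta ab$. Identify $A'[\nu]$ and $A''[\nu]$ with $\cO/\nu$. The kernel of $f_\gamma$ is then the graph of the multiplication by $\phi=-a/\bar b\in(\cO/\nu)^\times$, and
\begin{equation}\label{norm}
\delta\phi\bar\phi\equiv1\pmod\nu .
\end{equation}
Define $X_\nu$ as the set of $x\in X(\Qb)$ which admit an $\cO$-linear isogeny $f\colon A_0\to A_x$ with three properties: it respects the level structures, it multiplies the polarization by $\nu$, and its kernel is the graph of a solution $\phi$ of \eqref{norm}. The kernel determines $x$. The norm map on $(\cO/\nu)^\times$ has an image of bounded index in the units of $\cO_{K_0}/\nu$, so the number of solutions of \eqref{norm} is $\preceq C$. Thus $|X_\nu|\preceq C$.

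The group $\Gal(\Qb/k)$ acts on the torsion of $A'$ and $A''$ by characters $\chi',\chi''$ with values in $\widehat\cO^\times$. By the Weil pairing, $\chi'\bar\chi'$ and $\chi''\bar\chi''$ are both equal to the cyclotomic character. The Galois action multiplies $\phi$ by $\chi''/\chi'$, which preserves \eqref{norm}. So $X_\nu$ is Galois stable.

We claim that $x$ determines both $\nu$ and $f$. Let $(\tilde\nu,\tilde f)$ be a second pair for the same $x$. Since $A'$ and $A''$ have different types, $\tilde f=f\circ(\alpha',\alpha'')$ with $\alpha',\alpha''\in K^\times$. Both isogenies are injective on $A'$ and on $A''$, so $\alpha',\alpha''$ are units. Comparing polarizations gives $\tilde\nu/\nu=\alpha'\bar\alpha'=\alpha''\bar\alpha''$. All the conjugates of the algebraic integer $\tilde\nu/\nu-1$ have absolute value $<1$, so it is zero. Then $\alpha',\alpha''$ are roots of unity congruent to $1$ modulo $12$, and they are equal to $1$.

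Thus the $X_\nu$ are disjoint, the isogenies $f_x$ are compatible with the Galois action, and (ii) holds for $\Sigma^0$. Since $z\mapsto x(z)$ is injective on $\mathcal U$, we also see that $\gamma\in\Sigma^0$ is determined by $x_\gamma$, hence by $(\nu,\phi)$.

We discard the boundedly many $\nu$ with $X_\nu\not\subset X^\circ$, and the $O(C/p)$ values of $\nu$ which are not prime to $p$. The number of matrices removed is $\preceq C^2/p$, so the remaining set $\Sigma^1$ still satisfies $C^2\preceq|\Sigma^1|$.

\smallskip
\emph{The set $\Sigma$.} Let $\mathfrak P$ be a prime of $K$ above $p$, and put $\mathfrak p=\prod_i\sigma_i^{-1}\mathfrak P$, an ideal of norm $C$. Each $\gamma\in\Sigma^1$ has a reduction
$$\mathrm{red}(\gamma)=\bigl((a_i:b_i)\bmod\mathfrak P\bigr)_i\in\mathbb P^1(\mathbb F_p)^n .$$
We show that the number of pairs $(\gamma,\gamma')$ in $\Sigma^1$ with the same determinant and the same reduction is $\preceq C^2$.

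For such a pair, $\gamma''=\gamma^*\gamma'$ is a matrix of the same shape, of determinant $\nu^2$. Its entry $a''=ba'-ab'$ lies in $\mathfrak p$ and has conjugates $O(p)$. If $a''=0$, then $z_\gamma=z_{\gamma'}$ and $\gamma=\gamma'$. Otherwise, fix $\nu$ and the ideal $\mathfrak d=(a'',\nu)$; the number of choices is $\preceq C$. There are then $O(C/N\mathfrak d)$ possibilities for $a''$, which is a non-zero element of $\mathfrak p\mathfrak d$. The equation $b''\bar b''=\nu^2+\delta a''\bar a''$ leaves $\preceq1$ possibilities for $b''$, by the divisor bound. Finally, $\gamma\gamma''=\nu\gamma'$ gives $ab''+\bar ba''\equiv0\pmod\nu$, that is,
$$\phi^{-1}a''\equiv b''\pmod\nu .$$
This leaves at most $N\mathfrak d$ possibilities for $\phi$, hence for $\gamma$, and $\gamma'$ is then determined. The total is $\preceq C^2$.

By the Cauchy--Schwarz inequality, the number of values taken by $(\nu,\mathrm{red}(\gamma))$ on $\Sigma^1$ is $\succeq C^2$. Let $\Sigma$ contain one matrix for each value. Then (i) holds. The points of $\mathbb P^1(\mathbb F_p)^n$ impose independent conditions on the forms of multidegree $(p,\dots,p)$ over $\mathbb F_p$. So the evaluation matrix in (iii) has full rank modulo $\mathfrak P$, and (iii) follows.

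\smallskip
\emph{Heights.} The assertion on $\gamma$ is clear. The degree of $f_x$ is $O(C^2)$, so the Faltings height of $A_x$ is $O(\log p)$. The Hodge bundle is ample on $X$, and the comparison of heights in \cite{F} shows that $y(x)$ has height $O(\log p)$.

It remains to treat $e_x$. At an archimedean place, give $\cH$ the Hodge norm. At a finite place, the CM variety $A_x$ has potentially good reduction, and we give $\cH_x$ the norm defined by the de Rham homology of its smooth model. For these norms, $f_{x*}$ has operator norm $\le1$ at the finite places and $O(\sqrt p)$ at the others.

These norms differ from the maximum norm in the chosen frames by a factor at most $c_v\max(1,|y(x)|_v)^{O(1)}$, where $c_v$ depends only on the place of $k$ and is almost always $1$. At the archimedean places this follows from the compactness of $X$. At the finite places, $\cH$ comes from vector bundles on the moduli schemes of polarized abelian varieties of level $3$ and of level $4$, which are of finite type over $\ZZ[1/3]$ and $\ZZ[1/2]$. Cover these schemes by finitely many trivializing affine charts. The transition matrices to our frames, and their inverses, are fixed polynomials in $y$ and in the coordinates of the chart. For a suitable chart, the latter coordinates are integral at $x$. This gives the comparison, and (iv) follows by summing over the places.
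\end{proof}

\begin{lemma}
For $x\in X_\nu$, let $M_{x,v}$ be the maximum of $1$ and of the $v$-adic absolute values of the coefficients of the $J_{x,\gamma}(F)$, where $\gamma\in\Sigma_\nu$ and $F$ is a monomial of order $L\ge T$. Then $\sum_vn_v\log M_{x,v}\ll L\log p$.
\end{lemma}

\begin{proof}
Expand the coordinates $y$, and the matrix of $Y_x(s)$, in powers of $s$. The coefficients of $s^j$ are polynomials in $y(x)$ over $k$, independent of $x$, of degree $O(j+1)$, and the conjugates of their coefficients are bounded by $e^{O(j+1)}$.

We use two facts on the denominators of these polynomials. For $y$, they divide $c_6^{\,j}$ for a fixed integer $c_6$, by Eisenstein's theorem. For $Y_x$, the Gauss--Manin connection satisfies Galochkin's condition (\cite{A}, Chapters IV and V): the polynomials of index $\le j$ have a common denominator $q_j\le e^{O(j)}$.

Now $J_{x,\gamma}(F)$ is the product of a monomial in $U$, of at most $L$ coordinates $y$, and of $nd$ entries of $Y_x(s)e_xt(U)\gamma^*$. In a term of order $<T$, the $i$-th largest of the orders contributed by the last $nd$ factors is at most $T/i$. So the integer
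$$c_6^{\,T}\prod_{i=1}^{nd}q_{\lfloor T/i\rfloor}\le e^{O(T\log p)}$$
clears all the denominators. After multiplication by it, each coefficient of $J_{x,\gamma}(F)$ is a polynomial of degree $O(L)$ in $y(x)$ and in the entries of $e_x$ and $\gamma^*$. The coefficients of this polynomial are algebraic integers whose conjugates are bounded by $e^{O(L\log p)}$. We conclude by Proposition~1\,(iv).
\end{proof}

\section{The CM zeros of the differential field}

We prove Theorem~3 by the method of Pila and Zannier, in the form given to it in \cite{P}, \cite{U} and \cite{T}. The additional ingredient is \eqref{closure}, which allows us to take Galois conjugates of the transcendental point $\Pi(\tau)$.

View $f$ as a rational function on $\cP^\circ$, and let $\mathcal V$ be the closed set where it is not both regular and non-zero. This set is defined over a number field, which we again call $k$, and it is invariant under $Z_g$. Since $\mathcal V\ne\cP^\circ$, it contains none of the fibres $\cP_\tau=\Lambda^{-1}(\tau)$, $\tau\in Z_g$. These fibres are irreducible, being torsors over $S$ under a parabolic subgroup of $G$.

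Let $\mathfrak F\subset\fH_g$ be an open fundamental set for $\Gamma$, made of finitely many translates of a Siegel set. The restriction of $\Pi$ to $\mathfrak F$ is definable in $\RR_{\mathrm{an},\exp}$ (by \cite{PS} and differentiation). For $\tau_1\in\mathfrak F$ and $\gamma\in G(\RR)^+$, put
$$\mathcal V'=(\mathcal V\cap\cP_{\gamma\tau_1})\gamma\subsetneq\cP_{\tau_1},\qquad\Theta(\alpha)=\Pi(\alpha\tau_1)\alpha .$$
The map $\Theta$ is a local isomorphism from $\{\alpha\in G(\CC):\alpha\tau_1\in\fH_g\}$ to $\cP_{\tau_1}$. As $(\gamma,\tau_1)$ varies, the sets
$$\mathcal Z=\{\alpha\in G(\CC):\alpha\tau_1\in\mathfrak F,\ \Theta(\alpha)\in\mathcal V'\}$$
form a definable family. In this section, heights are multiplicative and constants depend only on $f$ and $\mathfrak F$.

\begin{lemma}
Let $\tau=\gamma\tau_1$, with $\gamma\in\Gamma$ and $\tau_1\in\mathfrak F$, be a CM point such that $\Pi(\tau)\in\mathcal V$. Let $s$ be its image in $S$, and put $N=[k(s):k]$. Then $\mathcal Z$ contains $\gg N$ algebraic points $\alpha$, of bounded degree and of height $\ll N^{O(1)}$, such that the points $\alpha\tau_1$ lie above distinct conjugates of $s$.
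\end{lemma}

\begin{proof}
Write $T_1=T_{\tau_1}$. By \eqref{closure}, $\mathcal V'$ contains $\Pi(\tau_1)T_1$. It is defined over $k(\tau_1)$, a field of bounded degree. So it also contains $\sigma(\Pi(\tau_1)T_1)$ for every $\sigma\in\Gal(\Qb/k(\tau_1))$.

Let $\tau_\sigma\in\mathfrak F$ lie above $\sigma s$. Its height is polynomially bounded in terms of the discriminant of the centre of the endomorphism ring \cite{PT}. That discriminant is polynomially bounded in terms of $N$ \cite{T}. So $\tau_1$ and $\tau_\sigma$ have bounded degree and height $\ll N^{O(1)}$.

Up to conjugation in $G(\CC)$, there are only finitely many possibilities for $T_1$. Hence $T_1$ is the stabilizer of the Hodge tensors in the spaces $\mathrm{End}(\QQ^{2g})^{\otimes m}$, with $m$ bounded. These tensors are the rational solutions of linear equations whose coefficients have bounded degree and height $\ll N^{O(1)}$. So they have a basis $(t_l)$ of integral tensors of size $\ll N^{O(1)}$.

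By Deligne's theorem \cite{D}, $\sigma$ transforms the $t_l$ into Hodge tensors $t_l^\sigma$ at $\tau_\sigma$, compatibly in de Rham and \'etale cohomology. The \'etale compatibility shows that the $t_l^\sigma$ are integral. The square of the Hodge norm of a Hodge tensor is its self-pairing under the polarization, up to sign, and $\sigma$ preserves this number. Since $\tau_\sigma$ has height $\ll N^{O(1)}$, the $t_l^\sigma$ also have size $\ll N^{O(1)}$. Now
$$\sigma\bigl(\Pi(\tau_1)T_1\bigr)=\Pi(\tau_\sigma)\cdot\{\alpha\in G:\alpha t_l=t_l^\sigma\text{ for all }l\}.$$
The last set is non-empty. It is defined by boundedly many equations of bounded degree and of height $\ll N^{O(1)}$, so it has a point $\alpha$ of bounded degree and height $\ll N^{O(1)}$. From $\Pi(\tau_\sigma)\alpha\in\mathcal V'\subset\cP_{\tau_1}$ we get $\alpha\tau_1=\tau_\sigma$ and $\alpha\in\mathcal Z$.
\end{proof}

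A weakly special subvariety of $\fH_g$ through $\tau'$ is an orbit $\cD=\bH(\RR)^+\tau'$. Here we take for $\bH$ its connected algebraic monodromy group. This is a semisimple $\QQ$-subgroup of $G$ without compact $\QQ$-factors, normalized by $\MT(\tau')$. The set $\cP_\cD=\Pi(\cD)\bH(\CC)$ is an algebraic variety, and the fibres of $\Lambda$ on it have dimension $\dim\bH$.

We use the Ax--Schanuel theorem with derivatives (\cite{MPT}, and \cite{BT} for this form). It states that if $\cD$ is the smallest weakly special subvariety containing an irreducible analytic germ $\mathcal W\subset\fH_g$, then the Zariski closure of $\Pi(\mathcal W)$ has dimension at least $\dim\mathcal W+\dim\bH$.

\begin{lemma}
Let $Y^\circ\subset\mathcal Z$ be an analytic branch, at a point $\alpha_0$, of an irreducible algebraic subvariety $Y$ of $G_\CC$. Let $\cD$ be the smallest weakly special subvariety containing $Y^\circ\tau_1$, and $\bH$ its group. Then $\mathcal Z$ contains the germ of $\bH(\CC)\alpha_0$ at $\alpha_0$.
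\end{lemma}

\begin{proof}
The variety $Y_1=\{(\alpha,e)\in Y\times\cP_\cD:\Lambda(e)=\alpha\tau_1\}$ has dimension at most $\dim Y+\dim\bH$. Let $Y_2\subset Y_1$ be the Zariski closure of the set of pairs
$$(\alpha,\ \Pi(h\alpha\tau_1)h),\qquad\alpha\in Y^\circ,\quad h\in\bH(\CC)\text{ near }1 .$$
It is irreducible. Let $Y_3\subset Y_2$ be the Zariski closure of the pairs with $h=1$.

Let $\mathcal W$ be the germ of $Y^\circ\tau_1$ at a general point. The variety $Y_3$ dominates the Zariski closure of $\Pi(\mathcal W)$, with general fibres of dimension at least $\dim Y-\dim\mathcal W$. By Ax--Schanuel, $\dim Y_3\ge\dim Y+\dim\bH$. Hence $Y_3=Y_2$. The morphism $(\alpha,e)\mapsto e\alpha$ sends $Y_3$ into $\mathcal V'$, so $\Theta(h\alpha_0)\in\mathcal V'$ for $h$ near $1$.
\end{proof}

Call a connected Lie subgroup $H\subset G(\RR)$ \emph{admissible} at $\alpha_0\in\mathcal Z$ if it satisfies three conditions: it is semisimple without compact factors, it is normalized by the Hodge circle of $\tau'=\alpha_0\tau_1$, and $\mathcal Z$ contains the germ of $H_\CC\,\alpha_0$. The orbit $H\tau'$ is then a totally geodesic complex submanifold. It determines $H$, because its tangent space, viewed in the Cartan decomposition at $\tau'$, generates the Lie algebra of $H$. The following argument is modelled on \cite{U}.

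\begin{lemma}
As $(\gamma,\tau_1,\alpha_0)$ varies, only finitely many groups occur as admissible groups for which $\dim H\tau'$ is maximal. Each of them is the non-compact part of $\bH(\RR)^+$, where $\bH\ne G$ is the group of a weakly special subvariety through $\tau'$.
\end{lemma}

\begin{proof}
Apply Lemma~6 to $Y=H_\CC\,\alpha_0$. The non-compact part of the resulting group $\bH(\RR)^+$ is admissible, and its orbit $\cD$ contains $H\tau'$. By maximality, it is equal to $H$. So the groups in question form a countable set. They also form a definable set, because the connected semisimple subgroups of $G(\RR)$ fall into finitely many conjugacy classes. A countable definable set is finite. Finally, if $\bH=G$, then $\mathcal V'$ contains an open subset of $\cP_{\tau_1}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~3]
Let $\tau$ be a CM point on the divisor of $f$. Then $\Pi(\tau)\in\mathcal V$, and Lemma~5 applies. By the height bound used in its proof, only finitely many $s$ have bounded degree $N$. So we may assume that $N$ is large.

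By Pila's counting theorem for definable families (\cite{P}, Theorem~3.6), the points of Lemma~5 are covered by $O(N^{1/2})$ connected, locally semi-algebraic subsets of $\mathcal Z$. One of these subsets contains two of the points, so $\alpha\tau_1$ is not constant on it. By curve selection, there is a real analytic semi-algebraic arc in $\mathcal Z$ along which $\alpha\tau_1$ is not constant, and whose origin $\alpha_0$ is such that $\tau'=\alpha_0\tau_1$ lies above a conjugate of $s$.

The complexification of this arc is a branch of an algebraic curve contained in $\mathcal Z$. By Lemma~6, there is a non-trivial admissible group at $\alpha_0$. By Lemma~7, $\MT(\tau')$ then normalizes one of finitely many semisimple $\QQ$-groups $\bH$ with $1\ne\bH\ne G$. (Here $\bH$ is recovered from $H$ as its Zariski closure over $\QQ$.)

The projector of $\mathrm{Lie}\,G$ onto $\mathrm{Lie}\,\bH$, orthogonal for the Killing form, is therefore a Hodge tensor at $\tau'$. It is not $G$-invariant, because $G$ is simple. Hence a conjugate of $s$ lies in a fixed finite union of proper special subvarieties of $S$. These subvarieties have only finitely many Galois conjugates, and the theorem follows.
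\end{proof}

\begin{remark}
The field studied in \cite{BZ} is defined with the derivations $\partial/\pi i\,\partial\tau_{jl}$, so it lies in $M(\pi)$. The theorem of \cite{O} on CM periods implies that $\pi$ is transcendental over $M_\tau$ at every CM point. Granting this, Theorem~3 holds for every non-zero $f\in M(\pi)$. Indeed, such an $f$ defines a proper closed subset $\mathcal V_1$ of $\cP^\circ\times\mathbb A^1$ over $\Qb$, which contains $(\Pi(\tau),\pi)$ whenever $\tau$ is on the divisor of $f$. At a CM point it must then contain $\{\Pi(\tau)\}\times\mathbb A^1$, and the proof above applies to $\mathcal V=\{e:\{e\}\times\mathbb A^1\subset\mathcal V_1\}$.
\end{remark}

\end{document}
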